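\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\cD{\mathcal D}\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cM{\mathcal M}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\ep{\varepsilon}\def\om{\omega}\def\si{\sigma}\def\la{\lambda}\def\La{\Lambda}\def\de{\delta}
\def\d{{\rm d}}\def\le{\leqslant}\def\ge{\geqslant}
\def\PU{\mathrm{PU}}\def\GL{\mathrm{GL}}\def\U{\mathrm U}\def\iso{\mathrm{iso}}
\DeclareMathOperator\Tr{Tr}\DeclareMathOperator\tr{tr}
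\DeclareMathOperator\Ker{Ker}\DeclareMathOperator\supp{supp}
\DeclareMathOperator\rank{rank}\DeclareMathOperator\GW{GW}\DeclareMathOperator\DT{DT}
\let\Im\relax\DeclareMathOperator\Im{Im}
\let\Re\relax\DeclareMathOperator\Re{Re}

\begin{document}

\title[Symplectic Donaldson--Thomas moduli spaces of curves]{Donaldson--Thomas moduli spaces of curves\\ on symplectic Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every tamed almost complex structure on a symplectic Calabi--Yau $6$-manifold we construct compact, oriented moduli spaces that take the place of moduli spaces of one-dimensional stable sheaves. They are cut out by finitely many equations on almost commuting matrices. We prove that their Euler numbers are the genus zero Gopakumar--Vafa invariants in all homology classes, which is a symplectic form of Katz's conjecture. The compactness theorem also holds on symplectic Calabi--Yau $8$-manifolds.
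\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Donaldson--Thomas \cite{DoTh} proposed to count instantons in dimensions $6,$ $7,$ and $8,$ and Donaldson--Segal \cite{DoSe} suggested that a taming condition should replace integrability, as it does in Gromov--Witten theory. Such a count needs orientations and compactness. Orientations are now well understood through Upmeier's bordism invariance theorem \cite{Upme} and its applications by Joyce--Upmeier \cite{JoUp}. Compactness has come from algebraic geometry, where coherent sheaves replace connections \cite{Thom}. A general almost complex manifold has no coherent sheaves. The difficulty is already present for sheaves supported on curves, since pseudo-holomorphic curves become singular and acquire multiplicities, and one must say what a stable sheaf on such a curve is.

This paper gives an answer for symplectic Calabi--Yau manifolds. Let $M$ be a compact symplectic $6$-manifold with $c_1(M)=0,$ let $J$ be \emph{any} tamed almost complex structure, and let $\beta\in H_2(M,\Z)$ have positive area. Our main result, Theorem~\ref{main}, constructs compact moduli spaces $\cM_{k,\beta},$ where the large integer $k$ plays the role of the holomorphic Euler characteristic. Each is the zero set of a section of an oriented vector bundle over a finite-dimensional manifold, so it has an Euler number in $\Z.$ We show that this number is the genus zero Gopakumar--Vafa invariant $n_\beta.$ For sheaves on projective threefolds the corresponding statement is the conjecture of Katz \cite{Katz}.

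The numbers $n_\beta$ are defined by a formal manipulation of Gromov--Witten invariants. Ionel--Parker \cite{IoPa} proved that they are integers, but this does not exhibit a space that they count; see the discussion in Doan--Ionel--Walpuski \cite{DIW}. The closest earlier approaches count embedded curves for generic $J.$ They are due to Doan--Walpuski \cite{DoWa2} for primitive classes and to Bai--Swaminathan \cite{BaSw} for classes of divisibility two. Doan--Walpuski \cite{DoWa3} also proposed to weight curves by vortices. Our construction needs neither genericity nor a condition on the divisibility of $\beta.$

The motivation is as follows. If $\mathcal F$ is a sufficiently positive sheaf on a curve in $M\subset\R^m,$ then the coordinate functions act on $H^0(\mathcal F)\cong\C^k$ by Toeplitz operators, which almost commute. Almost commuting matrices make sense on any smooth manifold, and we take them as the unknowns. We work on $M\times\C$ and impose a matrix version of the $\mathrm{Spin}(7)$-instanton equation. The equations are canonical only to leading order in the commutators, and we show that this suffices. The energy identity of gauge theory uses a closed $4$-form, which we do not have. It is replaced by an estimate for five Hermitian matrices (Proposition~\ref{null}), whose source is the integrality of a signature. One of the equations has an exactly integral trace. This gives a stability inequality, which excludes reducible solutions and makes the spectrum of a solution converge to a connected curve. The orientation is the Pfaffian of a skew form built from a symbol, in analogy with \cite{Upme}.

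Several ideas are taken from elsewhere. Matrices as branes on a curved space appear in Douglas \cite{Doug}, and holomorphic curves in flat space are described by matrices in Cornalba--Taylor \cite{CoTa}. The algebraic model is the description of sheaves by Kronecker modules \cite{AlKi}. Currents were attached to almost commuting operators by Helton--Howe \cite{HeHo}, and the signature we use is the index of Hastings--Loring \cite{HaLo} in a higher dimension. The final comparison with Gromov--Witten theory follows the cluster method of \cite{IoPa,DIW}.

We do not treat sheaves of positive rank or Gopakumar--Vafa invariants of higher genus. For projective $M$ we do not identify $\cM_{k,\beta}$ with a moduli scheme of sheaves.

\section{The matrix moduli spaces}\label{s2}

This section defines the equations and the moduli spaces that appear in \S\ref{s3}.

\subsection{Almost commuting matrices on a manifold}

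Write $\cH_k$ for the Hermitian $k\times k$ matrices, $\|A\|$ for the operator norm, and $\|A\|_2=(\Tr A^*A)^{1/2}.$ The notations $O$ and $O_2$ refer to these norms. Constants $C,c,\de>0$ may change from line to line, but never depend on $k$ or on the matrices. For a function, $\|f\|_*$ is a $C^r$-norm with $r$ large and fixed.

For $X\in\cH_k^m$ with $\sum\|X_i\|^2<R^2,$ the \emph{Weyl calculus} is $f(X)=\int\tilde f(\xi)e^{i\xi\cdot X}\d\xi,$ where $f(x)=\int\tilde f(\xi)e^{i\xi\cdot x}\d\xi.$ It depends only on $f$ near the ball of radius $R$ \cite{Ande}, so is defined for all smooth $f.$ Similarly, a smooth matrix-valued function $a(x,y)$ on $\R^m\times\R^m,$ called a \emph{symbol}, acts on tuples of $k\times k$ matrices by
\[
 \hat aB=\iint\tilde a(\xi,\eta)\,e^{i\xi\cdot X}Be^{i\eta\cdot X}\,\d\xi\,\d\eta.
\]
We always write $v=x-y,$ so $\hat v_iB=[X_i,B].$ A symbol is \emph{Real} if $a(y,x)=\overline{a(x,y)},$ and then $\hat a$ preserves Hermitian matrices. A \emph{Real bundle} is the image of a Real symbol with values in orthogonal projections. Put $Df(x,y)=\int_0^1\d f(tx+(1-t)y)\,\d t.$

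\begin{dfn}\label{domain}
Let $Y\subset\R^m$ be a submanifold and $\pi$ the nearest point projection of a tubular neighborhood. Let $\chi\colon\R^m\to[0,1]$ be smooth with compact support in this neighborhood, and put $K=Y\cap\supp\chi.$ Near $\supp\chi$ let $\nu(x)=x-\pi(x),$ and let $\tau(x)$ be the orthogonal projection onto $T_{\pi(x)}Y.$ Extend these smoothly to $\R^m.$ Functions and forms on $Y$ are extended using $\pi.$ The \emph{defect} of $X$ is
\[
 W=(F,G),\qquad F_{ij}=2\pi i[X_i,X_j],\qquad G=\nu(X),\qquad\ep=\|W\|_2.
\]
Fix $R$ large and then $\ep_0$ small, and define the $\U(k)$-invariant open set
\[
 \cX_k=\bigl\{X\in\cH_k^m\bigm|\textstyle\sum\|X_i\|^2<R^2,\ \chi(X)>\tfrac12,\ \ep<\ep_0\bigr\}.
\]
\end{dfn}

An \emph{expression} $h(X)$ is a matrix obtained from finitely many $f(X)$ by sums, products, adjoints, forming and extracting blocks, and applying smooth functions to Hermitian matrices. Expressions respect direct sums and unitary conjugation. Let $h_0$ be the function obtained for $k=1.$ The next lemma is proved in Appendix~\ref{sA}.

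\begin{lem}\label{calc}
The following hold on\/ $\cX_k,$ with suitable symbols\/ $b,\si.$
\begin{enumerate}
\item $f(X)g(X)=(fg)(X)+\hat bF+O_2(\ep^2),$ where\/ $b(x,x)F=\frac1{4\pi i}(\d f\wedge\d g)(F).$
\item Every expression satisfies\/ $h(X)=h_0(X)+\hat bF+O_2(\ep^2).$ If\/ $h_0|_K=0,$ then\/ $h(X)=\hat\si W+O_2(\ep^2).$ If\/ $h_0$ vanishes near\/ $\supp\chi,$ then\/ $\si$ involves only\/ $F.$
\item The derivative of\/ $f(X)$ is\/ $\widehat{Df},$ and\/ $[f(X),X_j]=\sum_i\widehat{D_if}[X_i,X_j].$ The second derivative of an expression in direction\/ $A$ has trace norm at most\/ $C\|A\|_2^2.$
\item The map\/ $a\mapsto\hat a$ preserves adjoints, and preserves products up to\/ $O(\ep).$ If\/ $a=0$ on\/ $K\times K,$ then\/ $\hat a=O(\ep).$ If\/ $a$ is Hermitian and\/ $a\ge0$ on\/ $K\times K,$ then\/ $\hat a\ge-C\|a\|_*\ep^\de.$
\end{enumerate}
The errors in \textup{(a)} and \textup{(d)} are bounded multilinearly in the norms\/ $\|\cdot\|_*.$
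\end{lem}

By (a) applied to $X_i\chi(X),$ the norms $\|X_i\|$ stay well below $R$ on $\cX_k.$ We tacitly require all expansions to hold on a larger set of the same kind, defined by a cut-off equal to $1$ near $\supp\chi.$ For small $\ep_0$ this set contains all $X$ with $\chi(X)>\frac14$ and $\ep\le C\ep_0.$

The defect obeys the linear relations
\begin{equation}\label{rel}
 v\wedge F=0,\qquad 2\pi i\,v_jG+\textstyle\sum_iD_i\nu\,F_{ij}=0,\qquad\tau(x)G=b(x,y)F,
\end{equation}
in the sense that $\hat\rho W=O_2(\ep^2)$ if \eqref{rel} is written as $\rho W=0.$ They come from the Jacobi identity, from Lemma~\ref{calc}(c), and from Lemma~\ref{calc}(a),(b) applied to $\tau\nu=0.$

For $x,y\in K$ and $a\in\C^m,$ the upper right entry of the defect of $\left(\begin{smallmatrix}x&ta\\t\bar a&y\end{smallmatrix}\right)$ is $t\la a+O(t^2),$ where
\[
 \la(x,y)a=\bigl(2\pi i\,v\wedge a,\ D\nu(x,y)a\bigr).
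\]
Hence $\rho\la=0,$ and an expression with symbol $\si$ has linearization $\si\la.$ If $x\ne y,$ the first two relations give $\Ker\rho=\Im\la.$ If $x=y,$ then $\Ker\rho$ is
\[
 \cS_x=\bigl\{(F,G)\bigm|F\in\La^2T_xY\otimes\C,\ \tau G=b(x,x)F\bigr\}.
\]
This contains the complexified normal space $N_x$ as the subspace $F=0.$

\subsection{Elliptic systems}

From now on $\dim Y=8.$

\begin{dfn}
A \emph{tamed structure} $(\om,J,\La)$ on $Y$ consists of a symplectic form $\om$ with integral class, an almost complex structure $J$ tamed by $\om,$ and a real subbundle $\La\subset\La^2_\C TY$ of rank $6.$ We require a complex volume form $\Omega_Y$ with $\Re\Omega_Y(\xi\wedge\xi)<0$ for $0\ne\xi\in\La.$
\end{dfn}

Such a $\La$ exists whenever $c_1(Y)=0.$ Write $F^{2,0}\in\La^2_\C TY$ for the image of a real bivector $F.$ The bivectors with $\om(F)=0$ and $F^{2,0}\in\La$ form the analogue of $\La^2_{21}$ in $\mathrm{Spin}(7)$-geometry. Let $Q=\R\oplus\La^2_\C TY/\La$ be the quotient of $\La^2TY$ by them. A decomposable $F$ has $F\wedge F=0,$ so
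\begin{equation}\label{lines}
 F\ne0\text{ decomposable and }F^{2,0}\in\La\quad\Longrightarrow\quad F\text{ spans a complex line.}
\end{equation}

\begin{dfn}
A \emph{moment map} for $\om$ is an expression $\mu(X)\in\cH_k$ such that $\mu_0=0$ near $K,$ the trace $\Tr\mu(X)$ is always an integer, and the symbol $\si_0$ of $\mu$ is $\om(F)$ on each $\cS_x.$ It is \emph{non-degenerate} if $\ell_0=\si_0\la\ne0$ for $x\ne y.$
\end{dfn}

\begin{ex}\label{exmu}
Represent a line bundle $L\to Y$ by a function $p$ with values in rank one projections of $\C^n.$ Then $H=p(X)$ is almost a projection of $\C^n\otimes\C^k,$ and the nearby spectral projection is $P=H+(1-2H)(H^2-H)+O_2(\ep^2).$ Let $\tr$ be the partial trace over $\C^n.$ By Lemma~\ref{calc}(a), the symbol of $\tr P-1$ on the diagonal is
\[
 \tfrac1{4\pi i}\tr\bigl((1-2p)\,\d p\wedge\d p\bigr)(F)=\tfrac i{2\pi}\tr(p\,\d p\wedge\d p)(F),
\]
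the Chern form of $L.$ On $\cS_x$ this does not depend on the extension of $p$ off $Y,$ as the variation of a projection is traceless. If $c_1(L)=[\om],$ then near $K$ the form $\om$ differs from the Chern form by a finite sum $\sum\d f_b\wedge\d g_b.$ Hence
\[
 \mu(X)=\tr P-1+2\pi i\textstyle\sum_b[f_b(X),g_b(X)]
\]
is a moment map, with trace $\rank P-k.$ To make it non-degenerate, embed $Y$ as $Y\times\{0\}\subset\R^{2m}$ and add $2\pi i\sum_i[X_i,X_{m+i}].$

By Lemma~\ref{calc}, isomorphic bundles give projections $P$ of equal rank. So $\rank P$ defines a homomorphism $K^0(Y)\to\Z$ for each $X$ of small defect.
\end{ex}

\begin{dfn}\label{system}
An \emph{elliptic system} for $(\om,J,\La)$ consists of a moment map $\mu,$ a Real bundle $E'=\Im e\subset\C^n$ of rank $m-2$ near $K\times K,$ and smooth $\U(k)$-equivariant families of orthogonal projections $\Pr_X$ of $\cH_k^n$ and of elements $s(X)\in\Im\Pr_X.$ We require $\Pr_X=\hat e+O(\ep)$ and $s(X)=\hat\si'W+O_2(\ep^2)$ for an $E'$-valued symbol $\si'.$ Put $E=\C\oplus E',$ $\si=(\si_0,\si'),$ and $\ell=(\ell_0,\ell')=\si\la.$ For $x,y\in K$ we require:
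\begin{itemize}
\item[(E1)] If $x\ne y,$ then $\Ker\ell=\C v.$
\item[(E2)] The map $\si'(x,x)$ is injective on $N_x,$ and the induced map $\cS_x/N_x\to E'/\si'(N_x)$ has kernel $\{F\mid F^{2,0}\in\La\}\otimes\C.$
\end{itemize}
A \emph{solution of degree} $d$ is an $X\in\cX_k$ with
\begin{equation}\label{eqs}
 \mu(X)=\tfrac dk\cdot1,\qquad s(X)=0.
\end{equation}
\end{dfn}

\begin{prop}\label{exist}
Every non-degenerate moment map extends to an elliptic system, and this can be done in smooth one-parameter families. Two elliptic systems with the same\/ $\mu,J,\La$ are homotopic, after an isomorphism of the bundles\/ $\Im\Pr.$
\end{prop}

\begin{proof}
Suppose $\si$ satisfies (E2). Near the diagonal we can then identify $E$ with $N\oplus(Q\otimes\C).$ Split $a=a_N+a_T$ into normal and tangential parts. The vector $\la a_T$ is $O(|v|)$ and satisfies \eqref{rel}, so it lies within $O(|v|^2)$ of $\cS_x.$ Therefore
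\begin{equation}\label{near}
 \ell a=\bigl(a_N+O(|v||a|),\ 2\pi i[\tau v\wedge a_T]+O(|v||a_N|+|v|^2|a_T|)\bigr).
\end{equation}
By \eqref{lines} and taming, the kernel of $a_T\mapsto[\tau v\wedge a_T]\in Q$ is spanned by $\tau v.$ Since $\la v=0,$ it follows that (E1) holds near the diagonal.

Near the diagonal put $E'=N\oplus(\La^2_\C TY/\La)\otimes_\R\C$ and $\si'(F,G)=((1-\tau)G,[F^{2,0}]),$ with everything evaluated at $\pi(\frac{x+y}2).$ Off the diagonal put $E'=\Ker\ell_0\cap v^\perp,$ and let $\si'(F,G)$ be the orthogonal projection of $\iota_vF/2\pi i|v|^2$ to $E'.$ On the overlap, the linearization of the first symbol identifies the second bundle with the first. Both linearizations then restrict to the identity on $\Ker\ell_0\cap v^\perp,$ so patching the symbols with a symmetric cut-off preserves (E1). Embed $E'$ in a trivial Real bundle, let $\Pr_X$ be the spectral projection near $\hat e,$ and put $s=\Pr_X\hat\si'W.$ The same construction works with a parameter.

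Given a second system, marked by tildes, define $U\colon E'\to\tilde E'$ off the diagonal by $U\ell'=\tilde\ell'$ on $\Ker\ell_0.$ By \eqref{near}, $U=\left(\begin{smallmatrix}1&O(1)\\0&1\end{smallmatrix}\right)+O(|v|),$ so its eigenvalues tend to $1$ at the diagonal. Let $\vartheta$ be a symmetric cut-off equal to $1$ near the diagonal, with small support. Then $\theta=\vartheta+(1-\vartheta)U$ is a smooth Real isomorphism, and $(1-t)\theta+tU$ is invertible off the diagonal for $0\le t\le1.$ Hence $\widetilde\Pr_X((1-t)\hat\theta s+t\tilde s)$ is a homotopy of elliptic systems, and $\widetilde\Pr_X\hat\theta$ is the required isomorphism.
\end{proof}

\begin{dfn}\label{support}
The \emph{current} of $X$ is $T_X(\alpha)=\sum_{i<j}\Tr(\alpha_{ij}(X)F_{ij})$ for $2$-forms $\alpha$ on $\R^m.$ Fix a bump function $g$ equal to $1$ on the unit ball and supported in the ball of radius $2,$ and put $g_{q,r}(x)=g((x-q)/r).$ The \emph{support} of $X$ is
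\[
 \supp X=\bigl\{q\in\R^m\bigm|\|g_{q,r_k}(X)\|\ge\tfrac12\bigr\},\qquad r_k=1/\log k.
\]
A \emph{$J$-cycle} $T$ is a finite sum of compact irreducible $J$-holomorphic curves with positive integer multiplicities. We say that $X_n$ \emph{converges} to $T$ if $T_{X_n}\to T$ weakly and $\supp X_n\to\supp T$ in the Hausdorff metric.
\end{dfn}

\subsection{Symplectic Calabi--Yau $6$-manifolds}\label{s23}

Let $(M,\om)$ be a compact symplectic $6$-manifold with $c_1(M)=0,$ and let $J$ be tamed by $\om.$ We assume that $[\om]$ is integral. This is no restriction on $J,$ since taming is an open condition. Choose a complex volume form $\Omega,$ which need not be closed, and a Hermitian metric $h,$ linear in its first argument.

Give $Y=M\times\C$ the product symplectic form, again written $\om,$ and the product almost complex structure. Let $z$ be the coordinate on $\C,$ and put
\begin{equation}\label{Lambda}
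 \La=\bigl\{\xi+\eta\wedge\partial_z\bigm|\xi\in\La^2_\C TM,\ \eta\in TM,\ \Omega(\xi\wedge\cdot)+h(\cdot,\eta)=0\bigr\}.
\end{equation}
This is a tamed structure, with $\Omega_Y=\Omega\wedge\d z.$ Choose an embedding of $Y$ and a cut-off $\chi$ equal to $1$ near $M\times\{0\},$ with $K$ the product of $M$ and a disc. Choose a non-degenerate moment map as in Example~\ref{exmu}, and extend it to an elliptic system.

\begin{dfn}
The \emph{matrix moduli space} of $(M,J)$ in degree $d$ is
\[
 \cM_{k,d}=\bigl\{X\in\cX_k\bigm|\mu(X)=\tfrac dk\cdot1,\ s(X)=0,\ \Tr z(X)=0\bigr\}\big/\PU(k).
\]
\end{dfn}

\section{Main results}\label{s3}

The genus zero Gopakumar--Vafa invariants $n_\beta$ are defined in terms of the genus zero Gromov--Witten invariants by $\GW_\beta=\sum_{r\gamma=\beta}r^{-3}n_\gamma.$

\begin{thm}\label{main}
Let\/ $(M,\om)$ be a compact symplectic\/ $6$-manifold with\/ $c_1(M)=0$ and\/ $[\om]$ integral, let\/ $J$ be any tamed almost complex structure, and make the choices in \textup{\S\ref{s23}}. Fix\/ $d\ge1.$ The following hold for all sufficiently large\/ $k$ coprime to\/ $d.$
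\begin{enumerate}
\item \textup{(Compactness and orientation)} $\cM_{k,d}$ is compact. It is the zero set of a section of an oriented vector bundle over an oriented manifold, whose rank and dimension are both\/ $(m-1)k^2+1.$
\item \textup{(Supports)} Every sequence\/ $[X_n]\in\cM_{k_n,d}$ with\/ $k_n\to\infty$ has a subsequence converging to a connected\/ $J$-cycle in\/ $M$ of area\/ $d.$ The homology class of a nearby cycle decomposes\/ $\cM_{k,d}$ into open and closed subsets\/ $\cM_{k,\beta},$ where\/ $\beta\in H_2(M,\Z)$ and\/ $\om(\beta)=d.$
\item \textup{(Gopakumar--Vafa invariants)} The Euler number\/ $\DT_k(\beta)\in\Z$ of\/ $\cM_{k,\beta}$ is
\[
 \DT_k(\beta)=n_\beta.
\]
In particular, it is independent of\/ $J,$ of\/ $k,$ and of the other choices.
\end{enumerate}
\end{thm}

The lower bound on $k$ depends on $d$ and on the data, including $J.$ The analytic content of Theorem~\ref{main} is the following result in dimension $8.$

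\begin{thm}\label{tech}
Fix\/ $d\ge1$ and an elliptic system for a tamed structure on an\/ $8$-manifold\/ $Y.$ Consider solutions of\/ \eqref{eqs} with\/ $k$ coprime to\/ $d.$
\begin{enumerate}
\item \textup{(Energy)} Every solution has\/ $\ep^2\le C/k.$
\item \textup{(Stability)} Every solution has trivial stabilizer in\/ $\PU(k).$
\item \textup{(Convergence)} Every sequence of solutions\/ $X_n$ with\/ $k_n\to\infty$ has a subsequence converging to a connected\/ $J$-cycle\/ $T$ of area\/ $d$ in\/ $\{\chi\ge\frac12\}.$ Moreover, $\frac d{k_n}\Tr f(X_n)\to T(f\om)$ for all\/ $f,$ and\/ $\|f(X_n)\|\to0$ if\/ $f$ vanishes near\/ $\supp T.$
\end{enumerate}
These statements are uniform in compact smooth families of systems.
\end{thm}

If $Y$ is a compact symplectic $8$-manifold with $c_1(Y)=0$ and $\chi=1$ near $Y,$ then (a) shows that the space of solutions is compact for large $k.$ We prove Theorem~\ref{tech} in \S\ref{s4} and Theorem~\ref{main} in \S\ref{s5}.

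\section{Energy, stability, and convergence}\label{s4}

\subsection{The energy estimate}

For a $4$-form $\psi$ on $\R^m,$ let $\cT(\psi)=\Tr\psi(X)(F\wedge F).$ Up to a constant this is $\sum\Tr(\psi_{ijkl}(X)F_{ij}F_{kl}).$ The following is proved in Appendix~\ref{sB}. Note that $\psi$ need not be closed.

\begin{prop}\label{null}
If\/ $\|\hat vF\|_2\le C\ep^{1+\de_0}$ for some\/ $\de_0>0,$ then\/ $|\cT(\psi)|\le C\|\psi\|_*\ep^{2+\de}.$
\end{prop}

\begin{proof}[Proof of Theorem~\textup{\ref{tech}(a)}]
Let $\om_J$ be the $(1,1)$-part of $\om.$ Consider real bivectors $F\ne0$ with $\om(F)=0$ and $F^{2,0}\in\La.$ Then $\Re\Omega_Y(F\wedge F)\le0.$ Equality holds only if $F$ is primitive of type $(1,1),$ and in that case $\om_J^2(F\wedge F)<0.$ So $\psi=-\om_J^2-C\Re\Omega_Y$ satisfies $\psi(F\wedge F)>0$ for all such $F,$ if $C$ is large.

By (E1), $\Ker\si\cap\Ker\rho=0$ off the diagonal. By (E2), the Hermitian form $\psi(\bar F\wedge F)$ is positive definite on $\Ker\si\cap\Ker\rho$ on the diagonal. After rescaling $\psi,$ compactness gives an inequality of Hermitian forms on $K\times K,$
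\begin{equation}\label{pointwise}
 |W|^2\le C|\si W|^2+C|\rho W|^2+\psi_x(\bar F\wedge F).
\end{equation}
For a solution, $\hat\si W=(\frac dk1,0)+O_2(\ep^2)$ and $\hat\rho W=O_2(\ep^2).$

First multiply \eqref{pointwise} by $|v|^2$ and apply Lemma~\ref{calc}(d). The identity $|v|^2F=v\wedge\iota_vF+\iota_v(v\wedge F)$ shows that each term of $|v|^2\bar F\wedge F$ contains a factor $v\wedge F$ or its conjugate. These terms contribute $O(\ep^3),$ by the Jacobi identity. Since also $\hat v1=0,$ we get
\begin{equation}\label{diag}
 \|\hat vW\|_2\le C\ep^{1+\de}.
\end{equation}
Thus Proposition~\ref{null} applies. Next multiply \eqref{pointwise} by $f(x)^2$ for a real function $f.$ This gives
\begin{equation}\label{local}
 \|f(X)W\|_2^2\le Ck^{-2}\|f(X)\|_2^2+C\|f\|_*^2\,\ep^{2+\de}.
\end{equation}
For $f=1$ and $\ep_0$ small the last term can be absorbed, so $\ep^2\le C/k.$
\end{proof}

For a symbol $b$ put $b_\Delta(x)=b(x,x).$ Taylor's formula and \eqref{diag} give
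\begin{equation}\label{freeze}
 \hat bW=b_\Delta(X)W+O_2(\|b\|_*\ep^{1+\de}).
\end{equation}
Combining this with Lemma~\ref{calc}(c) and \eqref{local}, every solution satisfies
\begin{equation}\label{dirichlet}
 k\,\|[f(X),X]\|_2^2\le Ck^{-1}\|(\d f)(X)\|_2^2+C\|f\|_*^2\,k^{-\de}.
\end{equation}

\subsection{The stability inequality}

\begin{prop}\label{stab}
Let\/ $X$ be a solution and\/ $\Pi$ an orthogonal projection of\/ $\C^k$ of rank\/ $0<j<k.$ Then\/ $\|[\Pi,X]\|_2^2\ge c/k.$ If\/ $j\le k/2d,$ then\/ $\|[\Pi,X]\|_2^2\ge cj/k.$
\end{prop}

\begin{proof}
Write $X=X_0+A,$ with $X_0$ block diagonal and $A$ off-diagonal for $\Pi.$ We may assume $\|A\|_2=\|[\Pi,X]\|_2\le\ep_0.$ The function $\varphi(t)=\Tr(\Pi\mu(X_0+tA))$ is even, by conjugation with $2\Pi-1.$ Lemma~\ref{calc}(c) gives $|\varphi''|\le C\|A\|_2^2.$ Now $\varphi(1)=dj/k,$ while $\varphi(0)=\Tr\mu(X_0|_{\Im\Pi})$ is an integer. Hence $\operatorname{dist}(dj/k,\Z)\le C\|A\|_2^2.$ Both claims follow, since $k$ and $d$ are coprime.
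\end{proof}

In particular, no such projection commutes with $X,$ which proves Theorem~\ref{tech}(b). The next result prevents the support from having thin parts that carry no mass.

\begin{prop}\label{density}
There is\/ $\theta_0>0$ such that for each fixed\/ $r\in(0,1]$ and all large\/ $k,$ every solution satisfies\/ $\|g_{q,r}(X)\|_2^2\ge\theta_0kr^2$ for all\/ $q\in\supp X.$
\end{prop}

\begin{proof}
Write $g_r=g_{q,r},$ $n(r)=\|g_r(X)\|_2^2,$ and $\Theta(r)=n(r)/kr^2.$ We use only radii $r\ge r_k,$ so the norms $\|g_r\|_*$ are bounded by powers of $\log k$ and can be absorbed in $k^{-\de}.$ By scaling of the Fourier transform, $\|g_r(X)\|\le C$ and $\|(\d g_r)(X)\|\le C/r.$ Since $g_r=g_rg_{r'}$ for $r'\ge2r,$ we have $c\le n(r)\le Cn(2r)$ for $r\ge2r_k.$

Let $4r_k\le r\le\frac12,$ and suppose that $\Theta(2r)\le\theta_0.$ Let $\la_1\ge\la_2\ge\cdots$ be the eigenvalues of $g_r(X),$ and let $\Pi_j$ project onto the first $j$ eigenvectors. Comparing matrix entries gives
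\begin{equation}\label{gaps}
 \textstyle\sum_j(\la_j-\la_{j+1})^2\|[\Pi_j,X]\|_2^2\le\|[g_r(X),X]\|_2^2.
\end{equation}
Let $j_1$ and $j_2$ be the numbers of eigenvalues that are at least $\frac34$ and at least $\frac14.$ From $(1-g_r)g_{r/2}=0$ we get $\|(1-\Pi_{j_1})g_{r/2}(X)\|_2\le Ck^{-\de},$ so $j_1\ge c\,n(r/2)>0.$ Also $j_2\le16n(r)\le Cn(2r),$ which is at most $k/2d$ if $\theta_0$ is small.

By Proposition~\ref{stab}, \eqref{gaps}, and \eqref{dirichlet},
\[
 \textstyle\sum_{j=j_1}^{j_2}j(\la_j-\la_{j+1})^2\le C\Theta(2r)+Ck^{-\de}.
\]
These gaps add up to at least $\frac12,$ so the Cauchy--Schwarz inequality gives
\[
 \tfrac14\le C\bigl(\Theta(2r)+k^{-\de}\bigr)\bigl(1+\log(j_2/j_1)\bigr).
\]
The term $k^{-\de}$ is negligible because $j_2/j_1\le k.$ As $j_2/j_1\le C\Theta(2r)/\Theta(r/2),$ we obtain, for small $\theta_0,$
\[
 \Theta(r/2)\le C\Theta(2r)e^{-c/\Theta(2r)}\le\Theta(2r)^{100}.
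\]

If $\Theta(r_0)\le\theta_0$ at a fixed radius $r_0,$ we can iterate this $i=\lfloor\log_4(r_0/r_k)\rfloor-2$ times. We reach a radius at which $\Theta\le\theta_0^{100^i},$ and $100^i\ge(\log k)^3$ for large $k.$ This contradicts $\Theta\ge c/k.$
\end{proof}

\subsection{Proof of Theorem~\ref{tech}(c)}

Pass to a subsequence such that $\supp X_n$ converges to a compact set $S,$ and $k_n^{-1}\Tr f(X_n)\to\int f\,\d\mathfrak m$ for all $f.$ By Lemma~\ref{calc}(d), $\mathfrak m$ is a probability measure.

\subsubsection*{The limit support}

If $q\notin\supp X$ and $f$ is supported in the ball $B(q,r_k),$ then $f=g_{q,r_k}f$ gives $\|f(X)\|\le\frac12\|f(X)\|+C\|f\|_*k^{-\de}.$ A partition of unity with $O(r_k^{-m})$ terms now shows that $\|f(X_n)\|\to0$ if $f$ vanishes near $S.$ A point $q\in\supp X$ gives a unit vector $u\in\Im g_{q,r_k}(X)$ with $f(X)u=f(q)u+o(1)$ for all $f.$ Taking $f=\chi$ and $f=\nu,$ we find $S\subset Y\cap\{\chi\ge\frac12\}.$

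By Proposition~\ref{density}, $\mathfrak m(B(q,r))\ge cr^2$ for $q\in S$ and $r\le1.$ Hence $S=\supp\mathfrak m,$ and $S$ has finite two-dimensional Hausdorff measure by Vitali's covering lemma.

Suppose $S$ is the disjoint union of non-empty compact sets $S_0$ and $S_1,$ and let $f=i$ near $S_i.$ Then $f(X_n)$ is close to a spectral projection $\Pi_n\ne0,1,$ and $\|[\Pi_n,X_n]\|_2\le2\|[f(X_n),X_n]\|_2.$ As $\d f$ vanishes near $S,$ \eqref{dirichlet} gives $k_n\|[\Pi_n,X_n]\|_2^2\to0.$ This contradicts Proposition~\ref{stab}, so $S$ is connected.

\subsubsection*{The limit current}

We have $|T_X(\alpha)|\le Ck^{-1/2}\|\alpha(X)\|_2.$ So a subsequence of $T_{X_n}$ converges to $T=\xi\mathfrak m,$ for a bivector field $\xi\in L^2(\mathfrak m).$ Terms of size $O_2(\ep^{1+\de})$ have trace $O(k^{1/2}\ep^{1+\de})=o(1),$ so by \eqref{freeze} only the diagonal values of symbols contribute in the limit. The relations \eqref{rel}, the equations \eqref{eqs}, and (E2) therefore give
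\begin{equation}\label{xi}
 \xi\in\La^2TY,\qquad\om(\xi)=d,\qquad\xi^{2,0}\in\La
\end{equation}
almost everywhere. In particular, $\supp T=S$ and $T(f\om)=d\int f\,\d\mathfrak m.$ Moreover, $T$ is closed, because $T(\d f\wedge\d g)=\lim2\pi i\Tr[f(X_n),g(X_n)]=0.$

A normal $2$-current concentrated on a set of finite two-dimensional Hausdorff measure is rectifiable, with real multiplicities \cite[Thm.~8.7]{AmKi}. So $\xi$ is decomposable. By \eqref{lines} and \eqref{xi}, the tangent planes of $T$ are positively oriented complex lines.

\subsubsection*{Integrality}

Let $L$ be any line bundle near $S.$ For large $n$ we may replace $\chi$ by a cut-off supported near $S$ and apply Example~\ref{exmu} to $L.$ It follows that $T(c_1(L))=\lim(\rank P-k_n)$ is an integer.

Let $\varphi\colon\R^m\to\R^3$ be linear. Then $\varphi_*T$ is the boundary of a compactly supported function of bounded variation. At a point $p$ outside the null set $\varphi(S),$ its value is, up to sign, $T(c_1(L))$ for the pullback $L$ of the Hopf bundle by $(\varphi-p)/|\varphi-p|.$ Hence $\varphi_*T$ has integer multiplicities. Almost every $\varphi$ is injective on $S$ outside a set of measure zero, and injective on almost all tangent planes. Therefore $T$ has integer multiplicities.

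A closed integral $2$-current whose tangent planes are positively oriented complex lines is a $J$-cycle. This is the regularity theorem of De~Lellis--Spadaro--Spolaor \cite{DSS}, in the form given in \cite[\S5]{DoWa1}. All constants above are uniform in compact families, so Theorem~\ref{tech} is proved.\hfill\qedsymbol

\section{Orientations and Euler numbers}\label{s5}

We return to $Y=M\times\C$ and prove Theorem~\ref{main}.

\subsection{Proof of Theorem~\ref{main}(a),(b)}\label{s51}

The holomorphic function $z$ is constant on a connected $J$-cycle. For a limit of points of $\cM_{k,d}$ the constant is zero, since $\Tr z(X)=0.$ By Theorem~\ref{tech}, for large $k$ all these points satisfy $\chi(X)\ge\frac34$ and $\ep\le\ep_0/2.$ Hence $\cM_{k,d}$ is compact. The space $\cZ(J)$ of connected $J$-cycles of area $d$ is compact and metrizable \cite[\S2]{DIW}, and the homology class is locally constant on it. This proves (b).

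\subsubsection*{The dimension}

Consider the open subset of $\cX_k$ where $\Tr\mu=d$ and $\PU(k)$ acts freely. Its quotient is a manifold of dimension $(m-1)k^2+1,$ oriented by fixed orientations of $\cH_k$ and of the Lie algebra. The equations form a section of the bundle with fiber
\begin{equation}\label{obs}
 \{B\in\cH_k\mid\Tr B=0\}\oplus\Im\Pr\nolimits_X\oplus\C.
\end{equation}
The space $K\times K$ deformation retracts onto a copy of $M\times M$ on which the two $z$-coordinates differ. There $E'\cong\Ker\ell_0/\C v,$ so $E'\oplus\C^2\cong\C^m$ as complex bundles on $K\times K.$ By Lemma~\ref{calc}(d), $\rank\Pr_X=(m-2)k^2.$ Thus \eqref{obs} has rank $(m-1)k^2+1.$

\subsubsection*{The orientation}

Over $M\times M\subset K\times K,$ where $z=0,$ consider the Real symbol
\[
 \cD=\bigl(\ell,\,2\pi i\langle v,\cdot\rangle\bigr)\colon\C^m\longrightarrow E\oplus\C.
\]
It is invertible off the diagonal. On the diagonal its kernel and cokernel are the complexifications of $TY=TM\oplus\C$ and of $Q\oplus\R\cong T^*M\oplus\R^2.$ By \eqref{near} and \eqref{Lambda}, its derivative in direction $v\in TM$ induces $2\pi i\,d_v$ from kernel to cokernel, where
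\[
 d_v(a,\zeta)=\bigl(\Omega(v\wedge a\wedge\cdot)+h(\cdot,\zeta v),\ \langle v,a\rangle,\ \om(v,a)\bigr).
\]
Give $TM\oplus\C$ the complex structure $I=(J,-i).$ For $v\ne0$ the first component of $d_v$ is complex linear, with kernel the complex line through $v.$ The last two components map this line to $\R^2$ with positive determinant.

Choose a symplectic form $S_1$ on the kernel that tames $I.$ Choose a symplectic form $S_2$ on the cokernel such that $d_v^*S_2$ tames $I$ for all $v\ne0.$ For example, take a large multiple of a Hermitian form on $T^*M$ plus the area form on $\R^2.$ These choices form a convex set. Regard $S_1$ and $S_2$ as skew endomorphisms, and extend $S_1\oplus S_2^{-1}$ from the diagonal to a Real skew-adjoint endomorphism $S$ of $\C^m\oplus E\oplus\C.$ We claim that
\[
 A=\begin{pmatrix}0&-\cD^*\\\cD&0\end{pmatrix}+tS
\]
is invertible on $M\times M$ for small $t>0.$ This is clear away from the diagonal. Near it, eliminating the invertible block leaves
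\[
 \begin{pmatrix}tS_1&-(2\pi i\,d_v)^*\\2\pi i\,d_v&tS_2^{-1}\end{pmatrix}+O(|v|^2+t^2).
\]
The leading matrix is homogeneous of degree one in $(t,v).$ It is invertible for $t=0$ and $v\ne0.$ For $t\ne0$ its Schur complement is $t^{-1}(t^2S_1+4\pi^2d_v^*S_2),$ which is invertible because the form in brackets tames $I.$ This proves the claim.

Extend $A$ to $K\times K$ by the contraction $z\mapsto0.$ By Lemma~\ref{calc}(d), $\hat A$ defines a $\U(k)$-invariant non-degenerate skew form on $\cH_k^{m+2}\oplus\Im\Pr_X.$ Its Pfaffian orients $\Im\Pr_X,$ and hence \eqref{obs}. The orientation is independent of $S$ and $t,$ and varies continuously in homotopies of systems. We will normalize it in Proposition~\ref{model} by an overall sign depending only on $k,m,d.$ This proves (a).\hfill\qedsymbol

\subsection{Local Euler numbers}\label{s52}

Let $\cU\subset\cZ(J)$ be compact and open. For large $k,$ the points of $\cM_{k,d}$ close to $\cU$ form a compact open subset, by Theorem~\ref{tech}(c). Let $\DT_k(\cU)$ be its Euler number. It is additive in $\cU,$ and has the following further properties for large $k.$

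\subsubsection*{Locality}
If all cycles of $\cU$ lie in an open set $U\subset M,$ we may replace $Y$ by $U\times\C$ and shrink $\chi.$ This follows from the last assertion of Theorem~\ref{tech}(c).

\subsubsection*{Deformation}
Consider a smooth path of tamed structures and elliptic systems on $Y.$ Suppose given a compact open subset of the total space of connected cycles $T$ with area $d$ and $T(z\om)=0,$ consisting of cycles in $\{\chi>\frac12\}.$ By Theorem~\ref{tech} the nearby solutions form a compact open set, so the Euler numbers at the two ends agree. In particular, by Proposition~\ref{exist} and compactness of cycles, $\cU$ extends to all nearby $J$ with the same Euler number.

\subsubsection*{Change of embedding}
Let $f\colon Y\to\R^{m'}$ be smooth, and embed $Y$ in $\R^{m+m'}$ as its graph. Adding the equation $X'=f(X)$ turns an elliptic system into an elliptic system with the same solutions. The new $\cD$ is homotopic, through symbols of the kind used in \S\ref{s51}, to the direct sum of the old one and the identity of $\C^{m'}.$ So the Euler number changes at most by a sign depending on $k,m,m'.$

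\begin{prop}\label{genus}
If all cycles in\/ $\cU$ lie in a sufficiently small tubular neighborhood\/ $U$ of an embedded curve\/ $C$ of positive genus, then\/ $\DT_k(\cU)=0$ for large\/ $k.$
\end{prop}

\begin{proof}
Choose a real $1$-form $\alpha$ on $M$ that is closed on $U$ and not exact on $C.$ Pull back $J\oplus i$ and $\La$ by the automorphism $(a,\zeta)\mapsto(a,\zeta-t\alpha(a))$ of $TY.$ For small $t$ this is a tamed structure, and $\cU$ extends to a compact open family of cycles over $U.$

A component of such a cycle is a map $(u,z)\colon\Sigma\to U\times\C,$ where $u$ is $J$-holomorphic and non-constant, and $\bar\partial z=t(u^*\alpha)^{0,1}.$ If $t\ne0,$ the real class $[u^*\alpha]$ has vanishing $(0,1)$-part, so it is zero. But $u$ has positive area, so its projection to $C$ has positive degree and is injective on real cohomology. Hence there are no such cycles for $t\ne0,$ and no nearby solutions for large $k.$
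\end{proof}

\subsection{The standard sphere}

An embedded $J$-holomorphic sphere is \emph{standard} if it has a neighborhood biholomorphic to a neighborhood of the zero section in $\mathcal O(-1)^{\oplus2}.$ Its multiples are isolated cycles.

\begin{prop}\label{model}
Let\/ $C$ be a standard sphere of area\/ $e,$ and let\/ $d=je.$ For large\/ $k,$ we have\/ $\DT_k(\{jC\})=0$ if\/ $j>1.$ If\/ $j=1,$ then\/ $\DT_k(\{C\})$ is a sign depending only on\/ $k,m,d.$
\end{prop}

We normalize the orientation so that this sign is $+1.$

\begin{proof}
We construct an elliptic system that can be solved exactly, using the conifold quiver of Klebanov--Witten \cite{KlWi}.

\smallskip\noindent\emph{The system.}
Identify $\mathcal O(-1)^{\oplus2}$ with the set $M_0$ of pairs $(p,n),$ where $p$ is a rank one orthogonal projection of $\C^2$ and $n=np$ is a $2\times2$ matrix. Here $\Ker p$ and $n$ vary holomorphically. This embeds $M_0\times\C$ in $\R^{14}.$ Write $V=\C^k$ and $X=(H,N,Z),$ where $H=H^*$ and $N=(N_{ba})$ act on $\C^2\otimes V,$ and $Z$ acts on $V.$ Let $P$ be the spectral projection near $H,$ and put
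\[
 \mu=e\Bigl(\tr P-1+\sum[N_{ba}^*,N_{ba}]+[Z^*,Z]\Bigr),\qquad
 N^\sharp=\begin{pmatrix}N_{22}&-N_{12}\\-N_{21}&N_{11}\end{pmatrix}.
\]
By Example~\ref{exmu}, $\mu$ is a moment map for a K\"ahler form in which the zero section has area $e.$ The remaining equations are
\begin{align}
 H-P&=0,&N(1-P)&=0,\label{normal}\\
 P\bigl(N^\sharp+[Z,N]^*\bigr)&=0,&(1-P)\bigl(N^\sharp N-Z^*\bigr)P&=0.\label{fterm}
\end{align}
The first takes values in the Hermitian matrices that commute with $P.$ The others take values in the spaces indicated by their factors $P$ and $1-P.$

A solution of \eqref{normal} gives a quiver representation. Put $V_1=\Im P,$ let $A_1,A_2\colon V\to V_1$ be the components of $P,$ and let $B_1,B_2\colon V_1\to V$ be the components of $N.$ Then $N_{ba}=B_bA_a.$ On the complex manifold of such pairs $(P,N)$ we have the $\GL(V)$-invariant function
\[
 \Psi=\Tr(N_{11}N_{22}-N_{12}N_{21})=\Tr(B_1A_1B_2A_2-B_1A_2B_2A_1).
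\]
A tangent vector is a pair $(w,u)$ with $w=wP$ and $u=Pu(1-P),$ where $\Ker P$ moves to the graph of $-u$ and $N$ changes by $w+Nu.$ We have $\d\Psi(w,u)=\Tr(N^\sharp w)+\Tr(N^\sharp Nu).$ The action of $Z$ generates the vector $\xi_Z=([Z,N]P,-PZ(1-P)).$ So \eqref{fterm} reads
\begin{equation}\label{grad}
 \d\Psi+h(\cdot,\xi_Z)=0,
\end{equation}
where $h$ is the Hermitian metric $\|w\|_2^2+\|u\|_2^2.$ Since $\d\Psi(\xi_Z)=0,$ this is equivalent to $\d\Psi=0$ and $\xi_Z=0.$

\smallskip\noindent\emph{Ellipticity.}
By \eqref{near}, conditions (E1) and (E2) can be read off from the linearization at $X=x\oplus y.$ The linearization of \eqref{normal} cuts out the tangent space to the manifold of triples $(P,N,Z).$ After a rotation of $\C^2$ we may assume that $A_1$ is invertible. In the coordinates $U=(A_1^{-1}A_2,B_1A_1,B_2A_1)$ we then have $\Psi=\Tr U_1[U_2,U_3]$ and $\xi_Z=[Z,U].$

Both $\d\Psi$ and $\xi_Z$ vanish at $x\oplus y.$ Differentiating $\d\Psi(\xi_Z)=0$ twice shows that the linearization of \eqref{grad} forces the variations of both to vanish. So $U_1,U_2,U_3,Z$ commute to first order. If $x\ne y,$ an off-diagonal variation is therefore tangent to the $\GL(2)$-orbit. As $\mu$ is a K\"ahler moment map on this manifold, its linearization forces the variation to be tangent to the $\U(2)$-orbit. This is (E1).

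As $y\to x,$ the leading term of \eqref{grad} is $\frac1{2\pi i}(\Omega(\xi\wedge\cdot)+h(\cdot,\eta)).$ Here $\xi_{ab}=2\pi i[U_a,U_b],$ $\eta_a=2\pi i[U_a,Z],$ and $\Omega=\d u_1\wedge\d u_2\wedge\d u_3$ is the holomorphic volume form of $M_0.$ This is (E2) for \eqref{Lambda}.

\smallskip\noindent\emph{Solutions.}
A solution of degree $je$ has $\dim V_1=k+j.$ The equation $\d\Psi=0$ says that $A_1B_bA_2=A_2B_bA_1$ and $B_1A_aB_2=B_2A_aB_1.$ So the pairs $(B_bA_a,A_aB_b)$ are endomorphisms of the representation. As $\xi_Z=0,$ the matrix $Z$ defines another one, commuting with these.

Let $(V',V_1')$ be a $Z$-invariant subrepresentation, and let $\Pi$ project onto $V'.$ Then $\Tr(\Pi\tr P)\le\dim V_1',$ and the commutators in $\mu$ contribute non-positively to $\Tr\Pi\mu.$ Hence
\[
 \dim V_1'\ge(1+j/k)\dim V'.
\]
Apply this to the kernel and image of an endomorphism commuting with $Z.$ Their dimensions add up to $(k,k+j),$ so equality holds for both. As $j$ and $k$ are coprime, the endomorphism is zero or invertible. After subtracting an eigenvalue, we see that it is a scalar.

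In particular $Z$ is a scalar, so $Z=0.$ No $A_a$ is invertible, so also $N=0.$ What remains is a representation $(A_1,A_2)$ of the Kronecker quiver with only scalar endomorphisms. Its Euler form gives $1-\dim\operatorname{Ext}^1=j^2.$ So there is no solution for $j>1.$

For $j=1$ the representation is rigid, so lies in the unique open orbit. This orbit contains at most one $\U(k)$-orbit of solutions, by the Kempf--Ness theorem \cite{King}. A solution is given by $V=\operatorname{Sym}^{k-1}\C^2$ and the projection $P$ onto $\operatorname{Sym}^k\C^2\subset\C^2\otimes V,$ by Schur's Lemma. The entries of $P$ are affine functions of the spin matrices divided by $k,$ so their commutators are $O(1/k).$ Together with $P^2=P$ and $\tr P=1+1/k,$ this gives $\ep=O(k^{-1/2})$ and $\chi(X)\to1.$ So the solution lies in $\cX_k.$

It is transverse. Identify $V$ and $V_1$ with the polynomials in $t$ of degree less than $k$ and at most $k,$ with $A_1=1$ and $A_2=t.$ The linearized equations give $\dot B_b(tf)=t\dot B_b(f)$ for $f\in V.$ Hence $t^k\dot B_b(1)\in V,$ and so $\dot B_b=0.$ They also make $\dot Z$ a traceless endomorphism, so $\dot Z=0.$ Finally $\dot P$ is tangent to the $\GL(V)$-orbit by rigidity, and to the $\U(k)$-orbit by the moment map equation. The Euler number of the model is therefore $\pm1.$

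\smallskip\noindent\emph{Comparison with the given system.}
Restrict to $U\times\C$ for a tubular neighborhood $U$ of $C,$ and transfer both systems to the product embedding in $\R^m\times\R^{14}.$ The two moment maps have the same trace by Example~\ref{exmu}, because $[L]-1=e([\mathcal O(1)]-1)$ in $K^0(U).$ So their convex combinations are moment maps, for forms that tame $J\oplus i.$ They are non-degenerate, since the two maps depend on separate variables. Join the two choices of $\Omega,$ of $h,$ and of the extension of $z$ by paths, using $H^1(U,\Z)=0$ for $\Omega.$ Proposition~\ref{exist} gives a homotopy of systems along which the only cycle is $jC\times\{0\}.$ The result now follows from \S\ref{s52}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(c)}

For a compact open set $\cU$ of connected cycles, the genus zero stable maps with cycle in $\cU$ form an open and closed subset of their moduli space. Their contribution $\GW(\cU)$ is additive and deformation invariant \cite[\S2]{IoPa}. Let $\operatorname{mob}$ be the M\"obius function. For $\cU\subset\cZ(J)$ put
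\[
 n(\cU)=\sum_{r\mid d}\operatorname{mob}(r)\,r^{-3}\GW\bigl(\{T\mid rT\in\cU\}\bigr).
\]
If $\cU$ consists of all cycles in class $\beta,$ this is $n_\beta.$ Let $\Delta(\cU)$ be the sequence $\DT_k(\cU)-n(\cU),$ indexed by $k$ coprime to $d$ and taken modulo sequences that are eventually zero. Then $\Delta$ is additive and invariant under small changes of $J.$ We show that $\Delta=0.$

The degree $j$ covers of a standard sphere $C$ contribute $j^{-3}$ \cite{Vois}. So $n(\{jC\})$ is $1$ for $j=1$ and $0$ otherwise, and $\Delta(\{jC\})=0$ by Proposition~\ref{model}. Also $\Delta(\cU)=0$ in the situation of Proposition~\ref{genus}, since $U$ then contains no rational curves.

We use the following transversality results, from \cite[\S\S5--7]{IoPa} and, without a bound on the genus, \cite[\S3]{DIW}. The space $\cJ$ of tamed almost complex structures has dense subsets $\cJ_*\subset\cJ_\iso.$ For $J\in\cJ_\iso$ all simple curves are embedded, pairwise disjoint, and isolated in their moduli spaces. For $J\in\cJ_*$ they are also regular. Moreover:
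\begin{itemize}
\item[(i)] Two points of $\cJ_*$ in a connected open subset of $\cJ$ are joined there by a path in $\cJ_\iso.$
\item[(ii)] If $J_0\in\cJ_*$ and $C_0$ is an embedded $J_0$-holomorphic sphere, there is a path $(J_t,C_t)$ of embedded spheres with $J_t\in\cJ_\iso$ and $C_1$ standard. The sphere $C_t$ is regular except at finitely many $t\in(0,1),$ where the projection from the universal moduli space to $\cJ$ has a fold.
\end{itemize}

It suffices to treat $J\in\cJ_\iso.$ Then $\cZ(J)$ is a countable compact metric space of multiples $jC$ of embedded curves, so it has a basis of compact open sets. If $J_n\to J$ and $j'C_n\to jC,$ then $j'$ divides $j.$ If $j'=j,$ then $C_n\to C$ as submanifolds, by Allard's theorem \cite[\S2]{DIW}. In particular, all other points of $\cZ(J)$ near $jC$ have smaller multiplicity.

We prove by induction on $j$ that, for all $J\in\cJ_\iso,$ the function $\Delta$ vanishes on compact open sets of cycles of multiplicity at most $j.$ Assume this for $j-1.$ Then $\Delta$ takes the same value $\Delta(J,C)$ on all small compact open neighborhoods of $jC.$ A compact open set of cycles of multiplicity at most $j$ has only finitely many points of multiplicity $j,$ so it suffices to show $\Delta(J,C)=0.$ We know this if $C$ has positive genus, so let $C$ be a sphere.

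For $J'\in\cJ_\iso$ near $J,$ deformation invariance and the inductive hypothesis give
\begin{equation}\label{sum}
 \Delta(J,C)=\textstyle\sum_{C'}\Delta(J',C'),
\end{equation}
where $C'$ runs over the $J'$-holomorphic spheres close to $C.$ We may therefore assume $J\in\cJ_*$ and choose a path as in (ii). By \eqref{sum}, $\Delta(J_t,C_t)$ is locally constant where $C_t$ is regular.

Near a fold, the regular spheres form two sheets over a connected open subset of $\cJ,$ and there are no spheres on the other side of the fold. By (i) and \eqref{sum}, $\Delta$ is constant on each sheet over $\cJ_\iso.$ Applying \eqref{sum} at the fold point shows that the two constants add up to zero. So $\Delta(J_t,C_t)$ changes at most by a sign at a fold. Hence $\Delta(J,C)=\pm\Delta(J_1,C_1)=0.$ This completes the induction and the proof of Theorem~\ref{main}.\hfill\qedsymbol

\appendix

\section{The Weyl calculus}\label{sA}

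This appendix proves Lemma~\ref{calc}. Write $U(\xi)=e^{i\xi\cdot X}.$ Duhamel's formula gives
\[
 [U(\xi),B]=i\int_0^1U(t\xi)\,[\xi\cdot X,B]\,U((1-t)\xi)\,\d t.
\]
The same formula with $\xi\cdot A$ in place of $[\xi\cdot X,B]$ gives the derivative of $U(\xi)$ in direction $A.$ The second derivative is an integral of products of two factors $\xi\cdot A$ and three unitaries. This proves (c) for $f(X).$ The case of an expression follows by the product and chain rules, since a smooth function of a Hermitian matrix is the case $m=1.$

Differentiating $U(t\xi)U((1-t)(\xi+\eta))U(t\eta)$ with respect to $t$ gives
\begin{equation}\label{bch}
 U(\xi)U(\eta)-U(\xi+\eta)=-\int_0^1\!\!\int_0^1(1-t)\,U_1\,[\xi\cdot X,\eta\cdot X]\,U_2\,\d t'\,\d t.
\end{equation}
Here each of $U_1$ and $U_2$ is a product of two exponentials, and the four frequencies add up to $\xi+\eta.$ So \eqref{bch} is $O_2(|\xi||\eta|\ep).$ We may therefore replace each of $U_1$ and $U_2$ by a single exponential, with an error $O_2(\ep^2)$ times a polynomial in $|\xi|,|\eta|.$ Integrating against $\tilde f(\xi)\tilde g(\eta)$ proves (a). Applying \eqref{bch} on the left and on the right proves the product rule in (d).

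For a Hermitian matrix-valued $f,$ differentiate $e^{i(u-t)f(X)}(e^{itf})(X)$ in $t$ and use (a). As before, this gives $e^{iuf(X)}=(e^{iuf})(X)+\hat bF+O_2(\ep^2),$ with bounds polynomial in $u.$ By Duhamel's formula, such an expansion persists when $f(X)$ is changed by $\hat b'F+O_2(\ep^2).$ Integration in $u$ and induction on the length of the expression give the first assertion of (b).

If $f|_K=0,$ then $\chi f=\sum f_i\nu_i$ by Taylor's formula, with $f_i=0$ if $f$ vanishes on $\supp\chi.$ So $\chi(X)f(X)=\sum f_i(X)G_i+\hat bF+O_2(\ep^2).$ Multiply by $\chi(X)^{-1}=(\theta\circ\chi)(X)+O(\ep),$ where $\theta(t)=1/t$ for $t\ge\frac14.$ This completes (b). The same argument in two variables proves the vanishing statement in (d).

Finally let $a\ge0$ on $K\times K,$ with $\|a\|_*=1.$ The symbol $a'=\chi(x)^2\chi(y)^2a(\pi x,\pi y)$ is non-negative everywhere. For $0<t<1,$ the symbol $b=(a'+t)^{1/2}$ satisfies $\|b\|_*\le Ct^{-C}.$ Hence $\hat a'+t=\hat b^2+O(\ep t^{-C}).$ Take $t$ to be a small power of $\ep,$ and conjugate by the inverse of $B\mapsto\chi(X)B\chi(X).$ This proves (d).\hfill\qedsymbol

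\section{The signature of five matrices}\label{sB}

This appendix proves Proposition~\ref{null}. By hypothesis, \eqref{freeze} holds with $F$ in place of $W.$

Let $f\colon\R^m\to\R^5$ have bounded $\|f\|_*,$ and put $Y_a=f_a(X).$ Let $\gamma_1,\ldots,\gamma_5$ be anti-commuting Hermitian $4\times4$ matrices with square $1.$ For $p\in\R^5$ define
\[
 D=\sum_a\gamma_a\otimes(Y_a-p_a),\qquad L=\sum_a(Y_a-p_a)^2,\qquad B=\sum_{a<b}\gamma_a\gamma_b\otimes[Y_a,Y_b].
\]
Then $D^2=L+B,$ and $L$ is invertible for all but finitely many $p.$ By Lemma~\ref{calc}(a) and \eqref{freeze},
\begin{equation}\label{B}
 2\pi i[Y_a,Y_b]=(\d f_a\wedge\d f_b)(X)F+O_2(\ep^{1+\de}).
\end{equation}
So $\|B\|_2\le C\ep$ and $\|[L,B]\|_2\le C\ep^{1+\de},$ uniformly for $p$ in a fixed large ball $\mathbb B.$

\subsection*{A heat kernel bound}

We first show that
\begin{equation}\label{heat}
 \int_{\R^5}e^{-tL}\,\d p\le(\pi/t)^{5/2}.
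\end{equation}
By the Lie product formula, $e^{-tL}$ is the limit of $(\prod_ae^{-t(Y_a-p_a)^2/n})^n.$ Each factor is a Gaussian average of unitaries $e^{i\xi(Y_a-p_a)}.$ So the product has the form $\int e^{-ip\cdot\xi}U_n(\xi)\kappa_t(\xi)\,\d\xi,$ where $\|U_n\|\le1$ and $\kappa_t$ is the Gaussian density with $\int e^{-ip\cdot\xi}\kappa_t\,\d\xi=e^{-t|p|^2}.$ Integrate against $e^{-\eta|p|^2},$ whose Fourier transform is positive. The result has norm at most $\int e^{-t|p|^2}\d p.$ Letting $n\to\infty$ and then $\eta\to0$ gives \eqref{heat}.

\subsection*{A formula for the signature}

Define a positive measure $\varpi$ on pairs $(\alpha,l)$ of eigenvalues of $D$ and $L,$ by giving a pair the trace of the product of its two spectral projections. Thus $\int\varphi_1(\alpha)\varphi_2(l)\,\d\varpi=\Tr\varphi_1(D)\varphi_2(L).$ The matrix element of $B$ between eigenvectors of $D$ and $L$ is $\alpha^2-l$ times their inner product. Hence
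\begin{equation}\label{joint}
 \int(\alpha^2-l)^2\varphi_1(\alpha)\varphi_2(l)\,\d\varpi=\Tr\bigl(\varphi_1(D)B\varphi_2(L)B\bigr).
\end{equation}

Products of one or three $\gamma$-matrices are traceless, so $\Tr D\varphi(L)=\Tr D^3\varphi(L)=0$ for all $\varphi.$ Put $u=\alpha/\sqrt l.$ The signature of $D$ is therefore
\[
 \operatorname{sig}D=\int\bigl(\operatorname{sgn}u-\tfrac12(3u-u^3)\bigr)\d\varpi=\int(1-u^2)^2q(u)\,\d\varpi,\qquad q(u)=\frac{(2+|u|)\operatorname{sgn}u}{2(1+|u|)^2}.
\]
Here $|q|\le1$ and $|q(u)-\frac38u|\le C|1-u^2|.$

Let $0<r<1,$ and let $\theta(l)$ be a cut-off equal to $0$ for $l\le r^2$ and to $1$ for $l\ge2r^2.$ Put $\varphi(l)=\theta(l)l^{-5/2}.$ Splitting the integral with $\theta$ and using \eqref{joint}, we get $\operatorname{sig}D=I_1+I_2+I_3,$ where
\[
 I_1=\tfrac38\Tr\bigl(DB\varphi(L)B\bigr),\qquad|I_2|\le Cr^{-6}\!\int|\alpha^2-l|^3\d\varpi,\qquad|I_3|\le\Tr\bigl(BL^{-2}1_{L\le2r^2}B\bigr).
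\]
By the Cauchy--Schwarz inequality, the integral in $I_2$ is at most $\|B\|_2\|D^2B-BL\|_2.$ As $D^2B-BL=[L,B]+B^2,$ we have $|I_2|\le Cr^{-6}\ep^{2+\de}$ on $\mathbb B.$ Also $l^{-2}1_{l\le2r^2}\le C\int_{r^{-2}}^\infty te^{-tl}\,\d t,$ so \eqref{heat} gives $\int|I_3|\,\d p\le Cr\ep^2.$

Take $r$ to be a sufficiently small power of $\ep.$ Then $|I_1|+|I_2|\le\frac12$ on $\mathbb B.$ Since $\operatorname{sig}D$ is an \emph{integer}, it follows that $|\operatorname{sig}D|\le2|I_3|.$ Hence $|I_1|\le|I_2|+3|I_3|,$ and
\begin{equation}\label{small}
 \int_{\mathbb B}|I_1|\,\d p\le C\ep^{2+\de}.
\end{equation}

\subsection*{Conclusion of the proof}

The trace of a product of five $\gamma$-matrices is a non-zero multiple of the alternating symbol. By Lemma~\ref{calc}, $\varphi(L)$ is the Weyl function of $\varphi(|f-p|^2)$ up to $O(r^{-C}\ep).$ With \eqref{freeze} and \eqref{B}, this gives
\[
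 I_1=c_0\,\cT\bigl(f^*(\varphi(|y-p|^2)\,\iota_{y-p}\mathrm{vol})\bigr)+O(r^{-C}\ep^{2+\de}),\qquad c_0\ne0,
\]
where $\mathrm{vol}=\d y_1\wedge\cdots\wedge\d y_5.$ By Newton's theorem on the field of a homogeneous ball, $\int_{\mathbb B}\varphi(|y-p|^2)(y-p)\,\d p$ is a fixed non-zero multiple of $y$ for $y$ well inside $\mathbb B.$ The cut-off $\theta$ does not affect this integral, by symmetry. So \eqref{small} gives
\[
 \cT(f^*\iota_y\mathrm{vol})=O(\ep^{2+\de}).
\]

Replace $f_1$ by $f_1+1$ and subtract. This shows $\cT(\d f_2\wedge\cdots\wedge\d f_5)=O(\ep^{2+\de})$ for any four functions of bounded norm. The form $\iota_y\mathrm{vol}-5y_1\d y_2\wedge\cdots\wedge\d y_5$ is a sum of products of four exact $1$-forms. Therefore $\cT(f_1\,\d f_2\wedge\cdots\wedge\d f_5)=O(\ep^{2+\de}).$ Taking $f_1$ to be a coefficient of $\psi/\|\psi\|_*$ and $f_2,\ldots,f_5$ to be coordinates proves Proposition~\ref{null}.\hfill\qedsymbol

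\end{document}
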